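\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\P{\mathbf P}
\def\fq{\mathbf F_{q^2}}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cO{\mathcal O}

\begin{document}
\title{On the number of points of a non-maximal curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hasse--Weil bound over $\fq$ is shown to be isolated in large genus. There are absolute constants $\delta>0$ and $q_0$ such that the following holds for $q\ge q_0$.
\begin{enumerate}
\item A curve of genus $g\ge q^{2-\delta}$ has either exactly $q^2+1+2qg$ rational points, or fewer than $q^2+1+\frac{11}{6}qg$.
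\item $N_{q^2}(g)<q^2+1+\frac{11}{6}qg$ for every $g\ge q^{2-\delta}$ which is not the genus of a quotient of the Hermitian curve.
\item The Hermitian curve is the only curve of genus at most $q^2/2$ with at least $q^2+1+\frac{11}{12}q^3$ rational points.
\end{enumerate}
The constant $11/6$ in (1) cannot be replaced by any number below $4/3$.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

Let $X$ be a curve of genus $g$ over $\fq$ with $N$ rational points. The Hasse--Weil bound reads
$$N\le q^2+1+2qg\,,$$
and $X$ is called \emph{maximal} when equality holds. Maximal curves of large genus are now well understood. Their genus is at most $q(q-1)/2$ \cite{ihara}, with equality only for the Hermitian curve \cite{rs}. Improving on \cite{ft}, Korchm\'aros and Torres \cite{kt} proved that
\begin{equation}\label{ktgap}
g\le\lfloor (q^2-q+4)/6\rfloor\,,\quad\text{or}\quad g=\lfloor (q-1)^2/4\rfloor\,,\quad\text{or}\quad g=q(q-1)/2\,.
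\end{equation}
Tafazolian \cite{ta} has proved their conjecture on Castelnuovo's and Halphen's numbers, with the dimension taken to be that of the Frobenius linear series. Ma and Wang \cite[Thm.~A]{mw} have shown that, for $q\ge125$, every maximal curve of genus $g>(q^{5/3}-2q+q^{2/3})/2$ is a Galois quotient of the Hermitian curve.

These theorems decide when $N_{q^2}(g)$, the largest value of $N$ in genus $g$, attains the bound. They do not say by how much it falls short otherwise. The improvement drawn from (\ref{ktgap}) in \cite{kt} amounts to at most three points. The arithmetic of Weil polynomials excludes further small defects and refines Ihara's bound, see \cite{lauter}, \cite{hl}, \cite{hmp}. To our knowledge, no previous result lowers the leading term $2qg$ in the range $g\le q(q-1)/2$.

Our main result, Theorem \ref{main}, provides absolute constants $\delta>0$ and $q_0$ such that, for $q\ge q_0$ and $g\ge q^{2-\delta}$,
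\begin{equation}\label{gap}
\text{either}\quad N=q^2+1+2qg\,,\qquad\text{or}\quad N<q^2+1+\tfrac{11}{6}\,qg\,.
\end{equation}
So in the gaps of (\ref{ktgap}) the bound is missed by a constant times $q^3$. Moreover, the classification of Ma and Wang extends, in this range, to all curves of defect at most $qg/6$. The proof is asymptotic, and we do not compute $\delta$ or $q_0$.

The theory of maximal curves starts from the fact that the divisors $qP+F(P)$, with $F$ the Frobenius morphism, are linearly equivalent \cite{fgt}. For a curve which is merely close to the bound, no linear series of small degree is given, and this equivalence has to be the conclusion of the argument. In Sect.~\ref{s3} we glue two Frobenius transforms of a vector bundle at the rational points, and obtain a globally generated bundle of small slope. A St\"ohr--Voloch inequality for its tensor square, combined with Zariski decomposition on a blow-up of $X\times X$, produces functions of degree about $q$. In Sect.~\ref{s4} we show that such functions map $X$ to a curve osculated to order $q$ by rational curves, and we find a pencil of degree less than $2q$ with a $q$-fold point. In Sect.~\ref{s5} the osculating curves sweep out a surface, on which they are shown to cut $X$ exactly in $qP+F(P)$.

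The Wronskians used throughout are those of St\"ohr and Voloch \cite{sv}. Measuring jets by Frobenius powers of an ideal is an idea from \cite{ms}, and Corollary \ref{embed} is modelled on the natural embedding theorem of \cite{kt1}. For curves already known to be maximal, a surface of small degree whose special sections are proved rational by height estimates is central to \cite{mw}. The proof of (\ref{gap}) does not use that paper.

The examples in Remark \ref{example} leave the following open.
\begin{question*}
Can $11/6$ in (\ref{gap}) be replaced by every constant greater than $4/3$?
\end{question*}

\section{Background}\label{s2}

\noindent\textbf{Convention.} The curve $X$ is projective, geometrically irreducible and non-singular, of genus $g\ge2$. Auxiliary curves on surfaces may be singular. We work over the algebraic closure $k$ of $\fq$, of characteristic $p$, and write $\Omega$ for an algebraic closure of $k(T)$. A point of $X(\Omega)\setminus X(k)$ is called \emph{generic}. Any two generic points are conjugate under ${\rm Aut}(\Omega/k)$.

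\subsection{Correspondences}

The Frobenius conjugates $X^{(p^i)}$ have the same $g$ and $N$ as $X$, and arise from $X$ by automorphisms of $k$. Put $X':=X^{(q)}$, $K:=k(X)$ and $K':=k(X')$. Let $\sigma:X\to X'$ and $\tau:X'\to X$ be the Frobenius morphisms of degree $q$, so that $F=\tau\sigma$. On $X\times X$ we have the diagonal $\Delta$ and $\Phi:=\{(Fu,u)\}$. On $X\times X'$ we have $\Gamma:=\{(u,\sigma u)\}$ and $\Gamma':=\{(\tau v,v)\}$. Each pair meets transversally at the rational points, and
$$\Delta\cdot\Phi=\Gamma\cdot\Gamma'=N,\quad \Delta^2=2-2g,\quad \Gamma^2=\Gamma'^2=q\Delta^2,\quad \Phi^2=q^2\Delta^2 .$$
``By symmetry'' refers to exchanging $(X,\sigma,\Gamma)$ with $(X',\tau,\Gamma')$. If an integral curve $B\subset X\times X'$ has degree $b>0$ over $X'$ and degree $b'>0$ over $X$, then $p_a(B)\ge g$, and adjunction gives
\begin{equation}\label{adj}
B^2\ge(2g-2)(1-b-b')\,.
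\end{equation}

Fix a generic point $x$ of $X$, and put
$$y:=\sigma x\,,\qquad w:=\tau y=Fx\,.$$
We identify $K'$ with $k(y)\subset\Omega$. The fibres of $\Gamma$ and $\Gamma'$ over $y$ are $qx$ and $w$, and $\cO_{qx}=K\otimes_{K'}\Omega$. Hence functions $b_i\in K\otimes K'$ are $K'$-linearly dependent on $\Gamma$ if and only if the $b_i(\cdot,y)$ are $\Omega$-linearly dependent on the scheme $qx$.

We also need Zariski decomposition, which holds in every characteristic \cite[Ch.~14]{badescu}. A big divisor $D$ on a smooth projective surface is a sum of $\mathbf Q$-divisors $D_++D_-$, with $D_+$ nef, $D_-$ effective, $D_+\cdot D_-=0$ and $\limsup 2h^0(mD)/m^2=D_+^2$.

\subsection{Orders and Wronskians}

The \emph{orders} of a subspace $V\subseteq H^0(X,L)$ are the vanishing orders at $x$ of the non-zero elements of $V_\Omega:=V\otimes\Omega$. By the $p$-adic criterion \cite[Cor.~1.9]{sv}, if $\epsilon$ is an order and $p\nmid\binom{\epsilon}{i}$, then $i$ is an order. So the residue of an order modulo $q$ is an order, and a positive order which is not a power of $p$ is the sum of two smaller orders.

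\begin{lemma}\label{wron}
Let $b_0,\dots,b_n$ be sections of $L\boxtimes L'$ on $X\times X'$. Assume that the span of the $b_i(\cdot,y)$ has dimension at least $n$, and let $\epsilon_0<\epsilon_1<\cdots$ be its vanishing orders at $x$. Then there are sections $c_i$, not all zero, of a line bundle on $X$ of degree
$$n(\deg L+q\deg L')+(2g-2)(\epsilon_0+\dots+\epsilon_{n-1})$$
such that $s(u,v):=\sum c_i(v)b_i(u,\sigma v)$ either is zero or vanishes to order exactly $\epsilon_n$ along $\Delta$. The latter holds if the span has dimension $n+1$.
\end{lemma}
\begin{proof}
Take the signed maximal minors of the matrix of Hasse derivatives $D_u^{(\epsilon_j)}b_i(u,\sigma v)|_{u=v}$, $j<n$. A derivative of order less than $\epsilon_j$ gives a combination of the preceding rows. So, as in \cite[Sect.~1]{sv}, the minors are sections of $(L\otimes\sigma^*L')^n\otimes\omega_X^{\epsilon_0+\dots+\epsilon_{n-1}}$.
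\end{proof}

\begin{lemma}\label{dich}
Let $s$ be a section of $L\boxtimes L''$ on $X\times X$ vanishing to order exactly $\epsilon$ along $\Delta$.
\begin{enumerate}
\item If $s|_\Phi=0$, then $N\le\epsilon(2g-2)+\deg L+\deg L''$.
\item Otherwise $s|_\Phi$ has a zero of order at least $\epsilon$ at each rational point, and $\epsilon N\le q^2\deg L+\deg L''$.
\end{enumerate}
\end{lemma}
\begin{proof}
Intersect the divisor of $s$ with $\Delta$ in the first case, and with $\Phi$ in the second.
\end{proof}

\subsection{Heights}

Let $h$ be the Weil height on $\P^r(\Omega)$, normalized by $h(1:f)=\deg f$ for $f\in K'$. The height of a tuple of polynomials is that of the vector of all their coefficients. By Gauss's lemma $h(PQ)=h(P)+h(Q)$, so a root of $P$ has height at most $h(P)$. If $\phi:\P^1\to\P^r$ is given by coprime forms of degree $n$, then
\begin{equation}\label{height}
nh(t)-(2n-1)h(\phi)\le h(\phi(t))\le nh(t)+h(\phi)\,.
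\end{equation}
The lower bound comes from the resultant of two general $k$-linear combinations of the forms.

\subsection{Nearly maximal curves}

We call $X$ \emph{nearly maximal} if $N\ge q^2+1+\frac{11}{6}qg$. Ihara's inequality \cite{ihara} gives $(N-q^2-1)^2\le g(q^4+2gq^2)$, so such a curve has $g\le 36q^2/49$.

From now on, except in \ref{main}--\ref{example}, $X$ runs through a sequence of nearly maximal curves with
\begin{equation}\label{seq}
q\to\infty\,,\qquad g=q^{2-o(1)}\,.
\end{equation}
The characteristic may vary. All choices are made for each member of the sequence, and all assertions concern sufficiently late members. A quantity is \emph{small} if it is at most $q^{o(1)}$, and \emph{low} if it is at most $q^{1+o(1)}$.

A \emph{space} is a finite-dimensional $k$-subspace $V$ of $K$ (or of $K'$) containing $1$, and $\deg V$ is the degree of its polar divisor. Thus $\deg(V_1V_2)=\deg V_1+\deg V_2$. A function, space or line bundle is called low if its degree is low. A non-constant $f\in\Omega(X)$ agrees with $f\circ F$ at the rational points, whence
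\begin{equation}\label{gon}
\deg f\ge N/(q^2+1)=q^{1-o(1)}\,.
\end{equation}

\section{On the gonality of a nearly maximal curve}\label{s3}

The aim of this section is the following result, which shows in particular that the gonality of $X$ is low.

\begin{theorem}\label{lowseries}
There is a low space $V\subset K$ with an order at least $q^{1-o(1)}$.
\end{theorem}

We need two lemmas on vector bundles. As usual, $\mu$ denotes degree divided by rank.

\begin{lemma}\label{jets}
Let $\cB$ be a vector bundle of rank $\rho$ on $X'$, generated by a finite-dimensional $k$-space $W$ of sections. Let $\ell\ge1$, and let $R$ be the rank of $W_\Omega\to\cB|_{\ell y}$. Then
$$(R/\rho-1)N\le \ell^2g+(q^2+\ell)\mu(\cB)\,.$$
\end{lemma}
\begin{proof}
Let $\cK_0$ be the kernel of the surjection $W\otimes\cO\to(\sigma\tau)^*\cB$, so that $\deg\cK_0=-q^2\deg\cB$. View local sections of $W\otimes\cO$ as sections of ${\rm pr}_1^*\cB$ on $X'\times X'$. Then $\cK_0$ consists of those vanishing on the Frobenius graph. Let $\cK_i\subseteq\cK_0$ consist of those which also vanish to order at least $i$ on the diagonal.

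The leading term embeds $\cK_i/\cK_{i+1}$ in $\cB\otimes\omega^i$, and it vanishes at the $N$ points where the two curves meet. A subsheaf of the globally generated bundle $\cB$ has degree at most $\deg\cB$. So, if $\rho_i\le\rho$ is the rank of $\cK_i/\cK_{i+1}$,
$$\deg(\cK_i/\cK_{i+1})\le\deg\cB+\rho_i\big(i(2g-2)-N\big)\,.$$
Sum over $i<\ell$, and use $\deg\cK_\ell\le0$ and $\sum_{i<\ell}\rho_i\ge R-\rho$.
\end{proof}

Fix $P_0\in X(k)$ and an integer $r>q+1$. For $m=q^{2\nu}>2g$ put
$$\cL:=F^\nu_*\cO(rmP_0)\,.$$
This bundle has rank $m$ and $\chi(\cL)\le rm$. By the projection formula,
\begin{equation}\label{van}
H^1(X,\cL\otimes A^{-1})=0\quad\text{for each line bundle $A$ of degree less than $r$.}
\end{equation}

\begin{lemma}\label{bundle}
There is a vector bundle $\cE$ of rank $(q+1)m$ on $X'$, generated by $H^0(\cL)$, such that $\mu(\cE)\le r+g/6$ and the evaluation map $H^0(\cL)\otimes\cO\to\sigma_*\cL$ factors through $\cE$.
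\end{lemma}
\begin{proof}
Let $\cE$ be the direct image on $X'$ of the restriction of ${\rm pr}_1^*\cL$ to $\Gamma+\Gamma'$. It is generated by $H^0(\cL)$ by (\ref{van}). It is an extension of $\sigma_*\cL$ by the subsheaf of $\tau^*\cL$ of sections vanishing at the rational points. Hence
$$\deg\cE=(q+1)\chi(\cL)+m\big(2q(g-1)-N\big)\,,$$
and $2qg-N\le qg/6$.
\end{proof}

For a divisor $Z$ on $X\times X$, let $e(Z):=Z\cdot(G_1+G_2)$, where $G_1,G_2$ are fibres of the two projections.

\begin{proposition}\label{curve}
There is an integral curve $C\ne\Delta$ on $(X\times X)_\Omega$, not a fibre, such that $e(C)=O(q^3/g)$ and the multiplicity of $C$ at $(x,x)$ is at least $e(C)g/(2000q^2)$.
\end{proposition}
\begin{proof}
Take $r=\lfloor g/100\rfloor$ and $A:=r(G_1+G_2)$, with $G_1,G_2$ the fibres over $P_0$. Apply Lemma \ref{jets} with $\ell=q$ to $\cB=\cE\otimes\cE$, generated by $H^0(\cL)^{\otimes2}=H^0(mA)$. This gives
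$$R\le\Big(\tfrac6{11}\big(1+\tfrac13+\tfrac1{50}\big)+o(1)\Big)q^3m^2\le\tfrac34\,q^3m^2\,.$$
The same bound holds for the quotient $(\sigma_*\cL)^{\otimes 2}$ of $\cB$, and at the generic point $y_1:=\sigma F^\nu x$. Let $u_1,u_2$ be the two pull-backs to $X\times X$ of a local parameter at $x$. Restricting $(\sigma_*\cL)^{\otimes2}$ to $qy_1$ amounts to restricting $\cO(mA)$ to the scheme at $(x,x)$ with ideal
$$\big((u_1-u_2)^{qm},\,u_1^{q^2m}\big)\,.$$
This ideal has colength $q^3m^2$. It contains $I^{2qm}$, where $I:=(u_1-u_2,u_1^q)$, and $I^{2qm}$ has colength $2q^3m^2+O(m)$. Hence $H^0(mA)\to\cO/I^{2qm}$ has cokernel of dimension at least $q^3m^2/4$. Letting $\nu\to\infty$ with $X$ fixed, we find
\begin{equation}\label{excess}
h^0\big(\cO(mA)\otimes I^{2qm}\big)\ge(r^2-2q^3+q^3/4)m^2-O(m)\,.
\end{equation}

Let $\pi$ be the blow-up of the first $q$ infinitely near points of $\Delta$ at $(x,x)$, and let $E$ be the sum of the total transforms of the exceptional curves. Then $E^2=-q$, and the elements of $I$ vanish on $E$. Put $D:=\pi^*A-2qE$, so that $D^2=2r^2-4q^3>0$. By (\ref{excess}), $D$ is big and $D_+^2\ge D^2+q^3/2$. Therefore
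$$2q\,E\cdot D_--\pi^*A\cdot D_-=-D\cdot D_-=-D_-^2\ge q^3/2\,.$$
Also $E\cdot D_-\le E\cdot D=2q^2$, because $D_+$ is nef.

Write $Z:=\pi_*D_-=\sum a_CC$. Let $n_1\ge\dots\ge n_q$ be the multiplicities of $C$ at the centres of $\pi$, and put $v(C):=\sum n_i$. As $E$ has non-positive degree on each exceptional curve, the above inequalities give
\begin{equation}\label{Z}
\sum a_Cv(C)\ge q^2/4\,,\qquad e(Z)\le4q^3/r\,.
\end{equation}

The diagonal contributes little to this sum. Indeed, $A-Z=\pi_*D_+$ is nef, so
$$r(q^2+1)\ge Z\cdot\Phi\ge a_\Delta N-2gq^2a_\Phi\ge a_\Delta N-2g\,e(Z)\,.$$
Thus $a_\Delta\le q/100$, while $v(\Delta)=q$. By (\ref{Z}), some component $C\ne\Delta$ of $Z$ satisfies
\begin{equation}\label{ratio}
v\ge eg/(2000q)\,,\qquad\text{where $v=v(C)$ and $e=e(C)$.}
\end{equation}
A fibre has $v\le e=1$, so $C$ is not a fibre. Moreover, $v/q\le n_1\le e$, which gives the bound on the multiplicity. Finally, by the genus formula,
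$$v^2/q-v\le\sum n_i(n_i-1)\le2p_a(C)\le e^2/2+2ge\,.$$
With (\ref{ratio}) this yields $eg^2/(2000^2q^3)\le e/2+2g+q$. Since $g^2/q^3\to\infty$, we get $e=O(q^3/g)$.
\end{proof}

\begin{lemma}\label{descent}
Every low function $\xi\in\Omega(X)^*$ is a quotient of two elements of $V_\Omega$, for some low space $V\subset K$.
\end{lemma}
\begin{proof}
Start with $V_0=k$. If $(V_i)_\Omega\cap\xi(V_i)_\Omega\ne0$, take $V=V_i$. Otherwise a general specialization $\xi_i\in K$ of $\xi$ satisfies $V_i\cap\xi_iV_i=0$, and we put $V_{i+1}:=V_i+\xi_iV_i$. Then $2^i=\dim V_i\le\deg V_i+1\le i\deg\xi+1$. So the process stops after $O(\log q)$ steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lowseries}]
Let $C$ be as in Proposition \ref{curve}, and let $C_0$ be a general specialization of $C$ over $k$. It is an integral curve different from $\Delta$, so $(x,x)\notin C_0$. Write $C(v)$ for the divisor cut by $C$ on $X\times\{v\}$. The class of $C-C_0$ lies in ${\rm Pic}^0(X\times X)={\rm Pic}^0X\times{\rm Pic}^0X$, so the class of $C(v)-C_0(v)$ does not depend on $v$. For a general $v\in X(k)$ we thus obtain a function $\xi$ with divisor
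$$C(x)+C_0(v)-C_0(x)-C(v)\,.$$
Its degree is at most $2e(C)$, which is low. It vanishes at $x$ to order at least $e(C)g/(2000q^2)$. By (\ref{gon}), $e(C)\ge q^{1-o(1)}$, so this order is at least $q^{1-o(1)}$. Now apply Lemma \ref{descent}, noting that the elements of $V_\Omega$ are regular at $x$.
\end{proof}

\section{On linear series of low degree}\label{s4}

\subsection{The orders of a low series}

\begin{lemma}\label{orders}
Let $L$ be a low line bundle on $X$ of degree $e\ge0$, and let $\beta$ be the small number $2qe/g$.
\begin{enumerate}
\item Every order of $H^0(L)$ is either at most $\beta$ or at least $q$. The least order exceeding $\beta$, if there is one, is a power of $p$.
\item $h^0(L)\le(\beta+1)(e/q+1)$.
\item An element of $H^0(L)\otimes K'$ which vanishes on $\Gamma$ also vanishes on $\Gamma'$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that some order exceeds $\beta$. Let $\epsilon_n$ be the first one, so that $n\le\beta+1$. A general subspace $V_0\subseteq H^0(L)$ of dimension $n+1$ has orders $\epsilon_0,\dots,\epsilon_n$. Apply Lemma \ref{wron} to a basis of $V_0$, with $L'$ trivial. We get a section $s$ of $L\boxtimes L''$, with $\deg L''\le q^{2+o(1)}=o(N)$, vanishing to order $\epsilon_n$ along $\Delta$.

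Since $\epsilon_nN\ge\max(N,3q^2e)$, case (2) of Lemma \ref{dich} is impossible. Hence $s|_\Phi=0$ and $\epsilon_n\ge(11/12-o(1))q$. In particular $\epsilon_n>2\beta$, so $\epsilon_n$ is a power of $p$ by the $p$-adic criterion. As $\epsilon_n>q/2$, we get $\epsilon_n\ge q$. This proves (1). Part (2) follows, as every order has the form $iq+j$ with $j\le\beta$.

Let $M\subseteq H^0(L)_\Omega$ consist of the sections vanishing on $qx$. The line $(V_0)_\Omega\cap M$ is spanned by $s(\cdot,x)$, which vanishes at $w$. These lines span $M$ as $V_0$ varies, because the $k$-points of a Grassmannian are dense over $\Omega$. This proves (3).
\end{proof}

\begin{corollary}\label{relation}
Let $V\subset K$ and $V'\subset K'$ be low spaces. If a small number of elements of $V\otimes V'$ are $K'$-linearly dependent on $\Gamma$, then they satisfy on $\Gamma$ a non-trivial relation of low height.
\end{corollary}
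\begin{proof}
Take a minimal dependent subset $b_0,\dots,b_n$. The orders $\epsilon_0,\dots,\epsilon_{n-1}$ in Lemma \ref{wron} are less than $q$, hence small. So the unique relation is given by a map $(c_0:\dots:c_n):X\to\P^n$ of degree at most $q^{2+o(1)}$. This map factors through $\sigma$, which has degree $q$.
\end{proof}

\begin{lemma}\label{simple}
There are low line bundles $L,L'$ and a section $H$ of $L\boxtimes L'$ on $X\times X'$ which vanishes with multiplicity one on both $\Gamma$ and $\Gamma'$.
\end{lemma}
\begin{proof}
By Theorem \ref{lowseries}, some low $L$ has an order exceeding $\beta$. Let $q_1$ be the least such order. It is a power of $p$ with $q\le q_1\le q^{1+o(1)}$. Put $X_1:=X^{(q_1)}$, and factor $F=\tau_1\sigma_1$ through $X_1$.

Take $V_0$ and $s$ as in the proof of Lemma \ref{orders}, and let $c\ge1$ be the vanishing order of $s(\cdot,x)$ at $w$. The line spanned by $s(\cdot,x)$ is the kernel of restriction from $(V_0)_\Omega$ to $q_1x$, so it is defined over $k(\sigma_1x)$. It therefore gives a section $H$ of $L\boxtimes L_1$ on $X\times X_1$, with $\deg L_1\le q^{2+o(1)}/q_1$, which is low. This section has multiplicity $1$ on the graph of $\sigma_1$, and multiplicity $c$ on the graph of $\tau_1$. Consequently $H(w,\cdot)$ vanishes to order exactly $cq^2/q_1$ at the generic point $\sigma_1x$, and simply at its Frobenius image $\sigma_1w$.

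The order $cq^2/q_1$ is at least $q^{1-o(1)}$, hence at least $q$. Transport $L_1$ to $X$ by an automorphism of $k$, and start again with this bundle in place of $L$. Now some element of $M$ vanishes simply at $w$, so we can choose $V_0$ with $c=1$. For the new $q_1$ we then have $q^2/q_1\ge q$. Thus $q_1=q$, and $H$ is as required.
\end{proof}

Dividing by a section of $L$ and a section of $L'$, we also regard $H$ as a function $\sum a_i\otimes f_i\in V\otimes V'$, with $V$ and $V'$ low.

\subsection{Osculating rational curves}

A \emph{slope} on $X$ or on $X'$ is a function $\lambda=db/da$, where $a,b$ are low functions and $da\ne0$. Counting zeros gives
\begin{equation}\label{slopedeg}
\deg\lambda\le2g-2+2\deg a+2\deg b=(2+o(1))g\,.
\end{equation}
We call $\lambda$ \emph{steep} if $\deg\lambda\ge q^{1+\eta}$ for a fixed $\eta>0$.

\begin{lemma}\label{slopes}
\begin{enumerate}
\item After passing to a subsequence, $X$ and $X'$ have steep slopes.
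\item Let $\lambda$ be a slope on $X'$. There are low spaces $V,V'$ and elements $U_0,U_1\in V\otimes V'$ such that $U_0$ vanishes on neither $\Gamma$ nor $\Gamma'$, and $\theta:=U_1/U_0$ restricts to $\lambda$ on $\Gamma'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The differential $\sum da_i\otimes f_i$ of $H$ in the first variable vanishes on $\Gamma$, since $d\sigma=0$. It does not vanish on $\Gamma'$, where $H$ has multiplicity one. Say $da_1\ne0$. The number of terms is small. If the largest degree of the slopes $da_i/da_1$ were low, then $\sum(da_i/da_1)\otimes f_i$ would contradict Lemma \ref{orders}(3). This gives a steep slope on $X$ along a subsequence, and we conjugate it to $X'$.

(2) We prove the symmetric statement, for a slope $db/da$ on $X$. By Lemma \ref{orders}(1), the monomials in $a,b$ of degree at most $n$ span a space of dimension at most $nq^{o(1)}$ on $qx$. So they are dependent for some small $n$. Let $G\in K'[A,B]$ be a non-zero polynomial of least degree with $G(a,b)=0$ on $\Gamma$. By Corollary \ref{relation}, we may take it of low height. Its coefficients restrict to $q$-th powers on $\Gamma$, so $G_A\,da+G_B\,db=0$ there.

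Suppose that $G_B$ is the zero polynomial. Then so is $G_A$, by minimality. Hence $p\le n$ and $G=G_1^p$ over $\Omega$. Now $G_1(a,b)$ vanishes at $x$ to order at least $q/p\ge q^{1-o(1)}$, hence to order at least $q$. This contradicts minimality.

Thus $G_B\ne0$. By minimality $G_B(a,b)$ does not vanish on $\Gamma$, and by the symmetric form of Lemma \ref{orders}(3) it does not vanish on $\Gamma'$. Finally, $db/da=-G_A/G_B$ on $\Gamma$.
\end{proof}

\begin{proposition}\label{param}
Let $\lambda$ be a steep slope on $X'$, with $\theta$ as in Lemma \ref{slopes}. Let $f_0=1,f_1,\dots,f_r$ be a basis of a low space in $K$. Then there is a tuple $\phi=(\phi_0,\dots,\phi_r)$ of coprime polynomials in $K'[T]$, of small degree and low height, such that
$$f_i=\phi_i(\theta)/\phi_0(\theta)\qquad\text{on $\Gamma$ and on $\Gamma'$,}$$
the denominator being non-zero on both curves.
\end{proposition}
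\begin{proof}
Let $f$ be one of the $f_i$, and choose a small integer $j\ge1$ with $q\deg f=o(jg)$. We claim that the $2j+2$ functions $\theta^l$, $f\theta^l$, $0\le l\le j$, are $K'$-linearly dependent on $\Gamma$.

Suppose not. Regard $U_0,U_1$ as sections of a line bundle, and write $f=g_1/g_0$ with sections $g_0,g_1$ having no common zero. Apply Lemma \ref{wron} to the products $b_i$ of the form $g_aU_0^{j-l}U_1^l$, with $n=2j+1$. Their orders $\epsilon_0,\dots,\epsilon_n$ are less than $q$, hence small. So the $c_i$ are sections of a bundle of degree at most $q^{2+o(1)}$, and case (1) of Lemma \ref{dich} is impossible. Therefore
$$s(Fv,v)=\sum c_i(v)\,b_i(Fv,\sigma v)$$
is non-zero, and vanishes to order at least $\epsilon_n\ge2j+1$ at each rational point.

The point $(Fv,\sigma v)$ lies on $\Gamma'$. So the common zeros of the $b_i(Fv,\sigma v)$ lie over zeros of $U_0|_{\Gamma'}$, and there are at most $q^{2+o(1)}$ such points. After removing their common divisor, the $b_i(Fv,\sigma v)$ are sections of a bundle of degree $q^2\deg f+jq\deg\lambda$. Hence
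$$(2j+1)\big(N-q^{2+o(1)}\big)\le q^2\deg f+jq\deg\lambda+q^{2+o(1)}\,.$$
By (\ref{slopedeg}), $N\le(1+o(1))qg$. This contradiction proves the claim.

By Corollary \ref{relation}, $fQ(\theta)=P(\theta)$ on $\Gamma$, for a non-zero pair $(P,Q)$ of polynomials of degree at most $j$ and low height. By Lemma \ref{orders}(3), the same holds on $\Gamma'$. Since $\lambda$ is steep, it is not a root of a non-zero polynomial of low height. Hence $Q\ne0$, and $Q(\theta)$ is non-zero on $\Gamma'$, and so on $\Gamma$. Finally $r$ is small, so we may pass to a common denominator and remove the common factor.
\end{proof}

\subsection{A pencil of degree less than $2q$}

The next step is the one which determines the constant $11/6$.

\begin{proposition}\label{pencil}
There is a function $\xi\in\Omega(X)$ of degree at most $(\frac{120}{61}+o(1))q$ with a zero of order $q$ at $x$.
\end{proposition}
\begin{proof}
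We use the symmetric form of Proposition \ref{param}. Let $\lambda'$ be a steep slope on $X$, and let $\theta'$ be the associated function, with $\theta'|_\Gamma=\lambda'$. Choose a low space $V'\subset K'$, with basis $f_0=1,f_1,\dots$, such that $H=\sum a_i\otimes f_i$ and the numerator and denominator of $\theta'$ lie in $K\otimes V'$. We obtain coprime polynomials $\phi_i\in K[T]$ of small maximal degree $n$. Their identity on $\Gamma$, together with (\ref{height}) and (\ref{slopedeg}), gives
\begin{equation}\label{nbound}
q\deg V'\le(2+o(1))gn\,.
\end{equation}
Evaluate the coefficients of the $\phi_i$ at $w$, and put $z:=\theta'(w,\cdot)\in\Omega(X')$. The fibre of $\Gamma'$ over $w$ is $qy$. So the identity on $\Gamma'$ says that
\begin{equation}\label{jetid}
f_i=\phi_i(z)/\phi_0(z)\qquad\text{on the scheme $qy$.}
\end{equation}

\emph{Step 1: a curve in $X\times\P^1$.} Put $P(u,T):=\sum a_i(u)\phi_i(T)$. By (\ref{jetid}), $P(u,z(v))$ is a unit multiple of $H(u,v)$ on $X\times qy$. Since $H$ has multiplicity one on $\Gamma$, this has three consequences:
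\begin{itemize}
\item $P(x,T)$ has a simple zero at $T=z(y)$;
\item $P(u,z(y))$ has a zero of order $q$ at $u=x$;
\item $P(u,z(\sigma u))$ vanishes to order at least $q^2$ at $u=x$.
\end{itemize}
Let $Y$ be the unique component of $P=0$ through $\tilde x:=(x,z(y))$. It is \'etale over $X$ at $\tilde x$, and it contains the graph of $z\circ\sigma$ over $q^2x$. It is the divisor of a section $P_1$ of $A\boxtimes\cO(c)$, where $1\le c\le n$ and $d:=\deg A$ is low. For general $t\in\Omega$, the function $\xi:=P_1(\cdot,z(y))/P_1(\cdot,t)$ has degree at most $d$ and a zero of order $q$ at $x$. In particular $d\ge q$. It remains to bound $d$.

\emph{Step 2: separation of jets.} Put
$$\ell:=\lfloor5q/12\rfloor\,,\qquad j:=\lceil\ell q/(nd)\rceil\,,\qquad r:=2d+2\,,$$
and take $\cL$ and $\cE$ as in Sect.~\ref{s3}. We claim that the sections of $\cL\boxtimes\cO(jn)$ on $X\times\P^1$ restrict surjectively to the subscheme $\ell q\tilde x$ of $Y$.

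Restriction to $Y$ is surjective, by (\ref{van}) and the K\"unneth formula. So it suffices to show that $H^1(Y,\cL|_Y\otimes\cN)=0$, where $\cN:=\cO_Y(jn)(-\ell q\tilde x)$ has degree $jnd-\ell q\ge0$. Let $Y_\nu$ be the inverse image of $Y$ under $F^\nu\times1$. This divisor is homeomorphic to $Y$ and generically \'etale over $X$, so it is integral. By adjunction,
$$2p_a(Y_\nu)-2\le2mdc+(2g-2)c<rmc\,.$$
By base change, our group is $H^1$ of the line bundle on $Y_\nu$ obtained by pulling back $\cO(rmP_0)$ and $\cN$. That bundle has degree at least $rmc$, which proves the claim.

\emph{Step 3: the inequality.} Let $\cM$ be the line bundle on $X'$ generated by the space $V'^{\,j+n}$. Write $z=z_1/z_0$ with $z_0,z_1\in V'_\Omega$ and $z_0(y)\ne0$. Two coprime binary forms of degree $n$ generate all forms of degree at least $2n-1$. So the products $T^l\phi_{i_1}\cdots\phi_{i_j}$, $l\le n$, span all polynomials of degree at most $(j+1)n$. By (\ref{jetid}), the restriction of $V'^{\,j+n}_\Omega$ to $qy$ therefore contains the unit $z_0^n\phi_0(z)^{-j}$ times every polynomial in $z$ of degree at most $jn$.

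By Step 2, $(H^0(\cL)\otimes V'^{\,j+n})_\Omega$ now maps onto $(\sigma_*\cL\otimes\cM)|_{\ell y}$. Thus Lemma \ref{jets} applies to $\cB=\cE\otimes\cM$ with $R/\rho\ge\ell q/(q+1)$. By (\ref{nbound}),
$$\mu(\cB)\le r+\frac g6+(j+n)\deg V'\le\Big(\frac16+\frac{2\ell}{d}+o(1)\Big)g\,.$$
Dividing the inequality of Lemma \ref{jets} by $q^2g$, we obtain
$$\frac{11}{6}\cdot\frac5{12}\le\frac{25}{144}+\frac16+\frac{5q}{6d}+o(1)\,,$$
that is, $d\le(120/61+o(1))q$.
\end{proof}

\section{On nearly maximal curves embedded in a surface}\label{s5}

\begin{theorem}\label{main}
There are absolute constants $0<\delta\le1/3$ and $q_0\ge125$ with the following property. If $q\ge q_0$, and $X$ is a curve over $\fq$ of genus $g\ge q^{2-\delta}$, then the following conditions are equivalent:
\begin{enumerate}
\item $\#X(\fq)\ge q^2+1+\frac{11}{6}qg$;
\item $X$ is maximal;
\item $X$ is a Galois quotient of the Hermitian curve over $\fq$.
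\end{enumerate}
\end{theorem}

The new assertion is (1)$\Rightarrow$(2). The implication (2)$\Rightarrow$(3) is the theorem of Ma and Wang quoted in the Introduction. Quotients of maximal curves are maximal, which gives (3)$\Rightarrow$(1).

\begin{corollary}\label{Nqg}
For $q\ge q_0$ and $g\ge q^{2-\delta}$,
$$N_{q^2}(g)<q^2+1+\tfrac{11}{6}qg\,,$$
unless $g$ is the genus of a Galois quotient of the Hermitian curve.
\end{corollary}

There are only $q^{o(1)}$ such genera \cite[Thm.~23.1]{mw}. The next corollary follows from (1)$\Rightarrow$(2), (\ref{ktgap}) and \cite{rs}, together with the Hasse--Weil bound for $g<q^{2-\delta}$.

\begin{corollary}\label{herm}
For large $q$, the Hermitian curve is the only curve over $\fq$ of genus at most $q^2/2$ with at least $q^2+1+\frac{11}{12}q^3$ rational points. In particular, $N_{q^2}(g)$ drops by at least $(\frac1{12}-o(1))q^3$ from $g=q(q-1)/2$ to the next genus.
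\end{corollary}

\begin{remark}\label{example}
Let $q$ be odd, $m\mid q+1$ and $a\in\mathbf F_q\setminus\{0,1\}$. The equations
$$z_1^{q+1}=t\,,\qquad z_2^m=1-t\,,\qquad z_3^2=t-a$$
define a Kummer cover of the line of degree $2m(q+1)$, with $2g-2=(3m-2)(q+1)-4m$. Its rational points lie over $\P^1(\mathbf F_q)$, and each $t\in\mathbf F_q\setminus\{0,1,a\}$ splits completely. If $q\to\infty$ with $(q+1)/m$ fixed, then $g\sim3mq/2$ and $N\sim\frac43qg$. So the constant in Theorem \ref{main}(1) cannot be less than $4/3$.
\end{remark}

We return to a sequence as in (\ref{seq}), passing to the subsequence of Lemma \ref{slopes}. Call a divisor on $X\times X'$ \emph{split} if its line bundle has the form $L\boxtimes L'$. Among the effective split divisors containing $\Gamma$, choose one, $\Theta$, for which the sum of
$$d_1:=\deg L\qquad\text{and}\qquad d_2:=\deg L'$$
is least. It contains no fibre, and $d_1,d_2$ are low by Lemma \ref{simple}. By Lemma \ref{orders}(3) and its symmetric form, $\Theta$ contains $\Gamma'$, and it is also minimal among the effective split divisors containing $\Gamma'$. So the choice of $\Theta$ respects the symmetry. Our goal is to show that $\Theta=\Gamma+\Gamma'$.

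Let $\xi$ be as in Proposition \ref{pencil}. Let $V\subset K$ be the product of three low spaces:
\begin{itemize}
\item a space defining the base-point-free series $|L|$;
\item a space as in Lemma \ref{descent} for $\xi$;
\item $\langle1,a,b\rangle$, where $db/da$ is steep.
\end{itemize}
Let $\iota:X\to\P^r$ be the morphism defined by $V$. Choose any steep slope $\lambda$ on $X'$, and let $\phi:\P^1\to\P^r$ be given by Proposition \ref{param}. Put $C:=\phi(\P^1)$. This is a geometrically integral rational curve of small degree, defined over $K'$. It contains the scheme $\iota(qx)$ and the point $\iota(w)=\phi(\lambda)$. Let $S$ be the smallest subvariety of $\P^r$ over $k$ containing $C$.

\begin{lemma}\label{surface}
\begin{enumerate}
\item A form of small degree over $\Omega$ which vanishes on $\iota(qx)$ vanishes on $C$.
\item $S$ is an irreducible surface of small degree containing $\iota(X)$, and it is smooth at the generic points of $\iota(X)$.
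\item $\iota$ is birational onto its image.
\item A resolution $\tilde S$ of $S$ has trivial Albanese variety.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On $qx$ the separating function $a$ is a function of $\theta(\cdot,y)$, so $\theta(\cdot,y)-\theta(x,y)$ is a local parameter at $x$. The pull-back of the form under $\phi$ thus has a zero of order at least $q$, and its degree is small.

(2) The variety $S$ is irreducible, of dimension at most two, and it contains $\iota(x)$, hence $\iota(X)$. The degree of $\iota(X)$ is not small. Otherwise $a,b$ would satisfy an irreducible equation of small degree over $k$, and $db/da$ would be low. So $C\ne\iota(X)$, and $S$ is a surface. We may assume $r\ge3$.

By Lemma \ref{orders}(2), $\dim V^n\le n^2q^{o(1)}$. So any four elements of $V$ satisfy a non-trivial homogeneous relation of small degree. By (1), it holds on $C$, hence on $S$. A general projection $S\to\P^3$ is finite and birational onto its image, so $\deg S$ is small. It maps the singular locus of $S$ into that of the image, which lies on a curve of small degree. Hence $\iota(X)$ is not contained in the singular locus.

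(3) The map $\iota$ is separable, and $\xi$ is the pull-back of a function on $\iota(X)$. So every point over $\iota(x)$ is a zero of $\xi$ of order $q$. But $\deg\xi<2q$.

(4) The Albanese map $\alpha$ of $\tilde S$ contracts the rational curve $C$. Thus $\alpha(\iota x)=\alpha(\iota Fx)$, that is, $\alpha\iota=\alpha\iota F$. Comparing degrees, $\alpha\iota$ is constant. So $\alpha$ maps $C$ to a $k$-point, and is constant by the definition of $S$.
\end{proof}

By Lemma \ref{surface}, near each of its generic points $u$ we may regard $X$ as a smooth curve on the smooth surface $S$.

\begin{proposition}\label{theta}
The fibre of $\Theta$ over $y$ is $\sum_u(C\cdot X)_u\,u$, the sum being taken over the generic points of $X$. Moreover, $d_1<2q$ and $d_2<2q$.
\end{proposition}
\begin{proof}
The sum is a divisor defined over $K'$ which contains $qx$. Its closure $\Theta_1$ in $X\times X'$ therefore contains $\Gamma$. By Lemma \ref{surface}(4), the Picard scheme of $\tilde S$ has dimension zero, so the class of the strict transform of $C$ is defined over $k$. The pull-back of this curve to $X$ differs from our sum by a divisor over $k$. Hence $\Theta_1$ is split, by the seesaw principle.

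Up to points over $k$, the fibre of $\Theta$ over $y$ is cut by a hyperplane of $\P^r$. This hyperplane contains $C$, by Lemma \ref{surface}(1). Thus $\Theta_1\le\Theta$, and equality holds by minimality.

To bound $d_1$, we use two facts about effective divisors $Z,Z'$ without common component on the smooth locus of $S$, neither of them containing $X$. First,
$$\min\big((Z\cdot X)_u,(Z'\cdot X)_u\big)\le(Z\cdot Z')_u\,.$$
Secondly, $\sum_u(Z\cdot Z')_u\le\deg Z\deg Z'$, by general projection to the plane and B\'ezout's theorem.

Write $\xi$ as a quotient of linear forms, and let $Z_0,Z_\infty$ be its divisors of zeros and poles on the smooth locus of $S$. Their degrees are small. Both $(Z_0\cdot X)_x$ and $(C\cdot X)_x$ are at least $q$, so $C$ is a component of $Z_0$. Therefore
$$d_1\le\sum_u(Z_0\cdot X)_u\le\deg\xi+\sum_u(Z_0\cdot Z_\infty)_u\le\big(\tfrac{120}{61}+o(1)\big)q<2q\,.$$
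By symmetry, $d_2<2q$.
\end{proof}

\begin{corollary}\label{embed}
The bundles $L$ and $L'$ are very ample. In particular, $\iota$ is an embedding.
\end{corollary}
\begin{proof}
A subseries of $|L|$ sends $u\in X$ to the fibre of $\Theta$ over $u$, a divisor on $X'$ of degree $d_2<2q$. The only point of multiplicity at least $q$ in this divisor is $\tau^{-1}u$, so the map is injective.

In suitable local parameters $t_1,t_2$ at $(u,\tau^{-1}u)$, the equation of $\Theta$ is $G=(t_1-t_2^q)G_1$, where $G_1(0,t_2)$ has order $i<q$. Then $G(0,t_2)$ has order $q+i$, while $(\partial G/\partial t_1)(0,t_2)$ has order $i$. These two are not proportional, so the map is an immersion. The same holds for $L'$ by symmetry.
\end{proof}

A general plane projection of $X'$, embedded by $L'$, is an immersion \cite[IV, Thm.~3.10]{hartshorne}. General affine coordinates $a',b'$ on it have differentials without common zero. From now on we take $\lambda=db'/da'$, so that
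\begin{equation}\label{lam}
h(\lambda)=\deg\lambda\ge2g-2\,.
\end{equation}

\begin{lemma}\label{inter}
Let $B\ne\Gamma'$ be a component of $\Theta$ of multiplicity $m$, with degree $b$ over $X'$ and degree $b'$ over $X$. Then, uniformly in $B$:
\begin{enumerate}
\item $B\cdot\Gamma'\ge b\,(2g-2-q^{1+o(1)})$;
\item if $b$ and $b'$ are small, $B\cdot\Gamma'\ge mb(2g-2)-q^{1+o(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(u,y)\in B(\Omega)$. We identify $X$ with $\iota(X)$, use coordinate vectors for $u$ and $\lambda$, and regard the $\phi_i$ as binary forms of degree $n$. Let $P$ be the greatest common divisor of the forms $u_j\phi_i-u_i\phi_j$. Its degree $c$ is at least the multiplicity of $C$ at $u$, which is positive by Proposition \ref{theta}.

At each place of $k(B)$, Gauss's lemma gives, for the maximum norms,
$$\|\phi(\lambda)\wedge u\|\le|P(\lambda)|\,\frac{\|\phi\|\,\|u\|}{\|P\|}\,\|\lambda\|^{n-c}\,.$$
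Here $P(\lambda)\ne0$, because $\phi(\lambda)=w\ne u$. Since $\iota$ is an embedding, the local intersection number of $B$ with $\Gamma'$ at the place is
$$-\log\frac{\|\phi(\lambda)\wedge u\|}{\|\phi(\lambda)\|\,\|u\|}\,.$$
Summing over the places, and using the product formula and (\ref{height}), we get
\begin{equation}\label{local}
\frac{B\cdot\Gamma'}{b}\ge h(\phi(\lambda))-h(\phi)-(n-c)h(\lambda)\ge c\,h(\lambda)-2n\,h(\phi)\,.
\end{equation}
With (\ref{lam}) and $c\ge1$, this proves (1).

Now let $b$ and $b'$ be small. Then $h(u)=(b'/b)\deg V$ is low. So is $h(P)\le h(\phi)+h(u)$, and so is the height of each root of $P$. The tangent line to a branch of $C$ at $u$ is spanned by the values of $\phi$ and of one of its Hasse derivatives at such a root. Hence it has low height. On the other hand, the tangent line to $X$ at $u$ has height
$$(b'/b)(2g-2+2\deg V)\ge q^{2-o(1)}\,.$$
So $X$ is tangent to no branch of $C$ at $u$, and the multiplicity of $C$ at $u$ equals $(C\cdot X)_u$. This is at least $m$, by Proposition \ref{theta}. Thus $c\ge m$, and (2) follows from (\ref{local}).
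\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that (1)$\Rightarrow$(2) fails for every choice of $\delta$ and $q_0$. Then there is a sequence of nearly maximal curves satisfying (\ref{seq}), none of which is maximal. We apply the preceding results to it.

Write $\Theta=\Gamma+\Gamma'+Z$. Since $d_1,d_2<2q$, the effective divisor $Z$ contains neither $\Gamma$ nor $\Gamma'$. Intersecting with $\Gamma'$ gives
\begin{equation}\label{final}
qd_1+d_2=N-q(2g-2)+Z\cdot\Gamma'\,.
\end{equation}
Lemma \ref{inter}(1), applied to $B=\Gamma$, shows that $N\ge q(2g-2)-q^{2+o(1)}$. So $Z\cdot\Gamma'\le q^{2+o(1)}$ by (\ref{final}). Applied to the components of $Z$, the same lemma now shows that the degree of $Z$ over $X'$ is small. By symmetry, so is its degree over $X$.

Suppose that $Z$ has a component $B$, with $m,b,b'$ as in Lemma \ref{inter}. By part (2) of that lemma, its symmetric form, and (\ref{adj}),
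\begin{align*}
\Theta\cdot B&\ge B\cdot\Gamma'+B\cdot\Gamma+mB^2\\
&\ge m(2g-2)\big(b+b'+(1-b-b')\big)-q^{1+o(1)}\ge q^{2-o(1)}\,.
\end{align*}
But $\Theta\cdot B=d_1b'+d_2b$ is low. Hence $Z=0$ and $d_1=d_2=q+1$. Now (\ref{final}) reads
$$N=(q+1)^2+q(2g-2)=q^2+1+2qg\,.$$
Thus the sequence contains maximal curves, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{badescu} L. B\u adescu, ``Algebraic Surfaces'', Universitext, Springer-Verlag, New York, 2001.

\bibitem{fgt} R. Fuhrmann, A. Garcia and F. Torres, \emph{On maximal curves}, J. Number Theory \textbf{67} (1997), 29--51.

\bibitem{ft} R. Fuhrmann and F. Torres, \emph{The genus of curves over finite fields with many rational points}, Manuscripta Math. \textbf{89} (1996), 103--106.

\bibitem{hmp} E. Hallouin, P. Moustrou and M. Perret, \emph{Refinements on higher order Weil--Oesterl\'e bounds via a Serre type argument}, arXiv:2506.05212.

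\bibitem{hartshorne} R. Hartshorne, ``Algebraic Geometry'', Grad. Texts in Math. 52, Springer-Verlag, New York, 1977.

\bibitem{hl} E.W. Howe and K.E. Lauter, \emph{Improved upper bounds for the number of points on curves over finite fields}, Ann. Inst. Fourier \textbf{53} (2003), 1677--1737.

\bibitem{ihara} Y. Ihara, \emph{Some remarks on the number of rational points of algebraic curves over finite fields}, J. Fac. Sci. Univ. Tokyo \textbf{28} (1981), 721--724.

\bibitem{kt1} G. Korchm\'aros and F. Torres, \emph{Embedding of a maximal curve in a Hermitian variety}, Compositio Math. \textbf{128} (2001), 95--113.

\bibitem{kt} G. Korchm\'aros and F. Torres, \emph{On the genus of a maximal curve}, Math. Ann. \textbf{323} (2002), 589--608; arXiv:math/0008202.

\bibitem{lauter} K. Lauter, \emph{Geometric methods for improving the upper bounds on the number of rational points on algebraic curves over finite fields}, with an appendix by J.-P. Serre, J. Algebraic Geom. \textbf{10} (2001), 19--36.

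\bibitem{mw} L. Ma and Y. Wang, \emph{Maximal curves of large genus or with many automorphisms}, arXiv:2612.22937.

\bibitem{ms} M. Musta\c t\u a and K. Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. \textbf{358} (2014), 861--878.

\bibitem{rs} H.-G. R\"uck and H. Stichtenoth, \emph{A characterization of Hermitian function fields over finite fields}, J. Reine Angew. Math. \textbf{457} (1994), 185--188.

\bibitem{sv} K.-O. St\"ohr and J.F. Voloch, \emph{Weierstrass points and curves over finite fields}, Proc. London Math. Soc. \textbf{52} (1986), 1--19.

\bibitem{ta} S. Tafazolian, \emph{A proof of the Korchm\'aros--Torres conjecture on the genus of maximal curves}, arXiv:2612.02651.

\end{thebibliography}
\end{document}
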